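# Integral solutions of Gauss–Manin equations of abelian type are algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A conjecture of André–Christol, Movasati and Lam–Litt predicts that a solution of an algebraic differential equation is algebraic if its Taylor series at a nonsingular point has only finitely many primes in its denominators. We prove it, for all initial conditions, for the Gauss–Manin connection of any smooth projective family at a fibre of abelian type. This covers all families of curves, abelian varieties and K3 surfaces. We also prove it for incomplete abelian integrals and for rank one isomonodromy on abelian schemes. As an application, the vector fields attached to quasi Jacobi forms have no integral solution through an algebraic point. The main tool is an analogue modulo primes of Wüstholz's analytic subgroup theorem.

## 1. Introduction

Cao, Movasati and Villaflor Loyola [CMV] realize the differential equations of quasi Jacobi forms as vector fields built from a Gauss–Manin connection. The classical solutions have integral Fourier expansions at the cusp. What does integrality of a solution mean away from the singularities?

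By Eisenstein's theorem, an algebraic power series has only finitely many primes in its denominators. The converse is conjectured for solutions of differential equations at nonsingular points. The linear case is attributed to André and Christol [An2, Remarque 5.3.2], and the general case is due to Movasati [Mo] and Lam–Litt [LL].

Lam and Litt assume only *$\omega(p)$-integrality*: the coefficients of degree less than $\omega(p)$ are $p$-integral, for some function with $\omega(p)/p\to\infty$. In this form the conjecture implies the Grothendieck–Katz $p$-curvature conjecture.

For Gauss–Manin connections, the best previous results known to me are these.

- Katz [Ka] treats the case where *all* solutions are integral.
- Lam and Litt treat initial conditions in the span of cycle classes [LL, Theorem 1.3.3]. They treat arbitrary initial conditions for families of elliptic curves and their symmetric powers [LL, §4].
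- Ren [Re] treats K3 surfaces over number fields, with initial condition in the line $H^{2,0}$.

For isomonodromy equations, Lam and Litt treat initial conditions that are Picard–Fuchs equations.

### Conventions

Let $K\subset\mathbb C$ be a number field. We write $\mathfrak p$ for a prime of $K$, $p$ for its residue characteristic, and $O$ for the ring of integers of $K_\mathfrak p$. Objects over $K$ are spread out away from finitely many primes, which always include the ramified ones. Thus a $K$-vector space $V$ has a lattice $V_O$ for almost all $\mathfrak p$.

For a bounded function $a$ on primes, put
$$\mu(a)=\liminf_{x\to\infty}\frac1{[K:\mathbb Q]\log x}\sum_{\mathfrak p:\ p\le x}a(\mathfrak p)\frac{\log \mathrm N\mathfrak p}{p}.$$
For a set of primes, $\mu$ means $\mu$ of its indicator function. This lower mean is superadditive, satisfies $\mu(1)=1$, and is unchanged by finite extension of $K$. We therefore enlarge $K$ freely. Over $\mathbb Q$ it agrees with natural density when the latter exists.

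Let $\gamma$ be a formal map from $\operatorname{Spf}K[[t_1,\dots,t_d]]$ to a $K$-variety. It is *$\mathfrak p$-integral to order $M$* if the coefficients of degree $<M$ of its affine coordinates lie in $O$. Let $\Sigma_e(\gamma)$ be the set of $\mathfrak p$ at which $\gamma$ is not integral to order $ep$. Algebraic changes of coordinates alter this set by finitely many primes.

Call $\gamma$ **weakly integral** if $\mu(\Sigma_e(\gamma))=0$ for every $e$. Then
$$\text{algebraic}\ \Rightarrow\ \text{integral}\ \Rightarrow\ \omega(p)\text{-integral}\ \Rightarrow\ \text{weakly integral}.$$

Throughout, $S$ is a smooth geometrically connected $K$-variety and $s\in S(K)$. For a vector $v$ in the fibre at $s$ of a flat bundle, $\hat v$ denotes the formal horizontal section through $v$.

A smooth projective variety is **of abelian type** if its motive, in the sense of André [An1], lies geometrically in the tensor category generated by abelian varieties. Examples are curves, abelian varieties, K3 surfaces and cubic fourfolds [An1], Fermat hypersurfaces [SK], and their products.

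### Results

**Theorem A.** *Let $X\to S$ be smooth and projective, with $X_s$ of abelian type. Let $\mathcal V=H^m_{\rm dR}(X/S)$ have rank $r$, where $m\ge1$.*

1. *There is an integer $e$ such that, for every $v\in\mathcal V_s\otimes\bar K$ with $\hat v$ not algebraic,*
$$\mu(\Sigma_e(\hat v))\ge\frac1{mr}.$$
2. *In every subquotient of a tensor construction on $\mathcal V$, weakly integral horizontal sections at $s$ are algebraic.*
3. *Let $\Psi$ be the fundamental matrix of $\mathcal V$ in an algebraic frame, with $\Psi(s)=1$. Let $y$ be a $K$-point of a variety with a $\mathrm{GL}_r$-action. If $\Psi y$ is weakly integral, it is algebraic.*

Part 3 covers nonlinear equations such as matrix Riccati equations. By specialization (§5.4), Conjecture 1.3.1 of [LL] holds for these connections over $\mathbb C$ as well.

The hypothesis concerns only the fibre $X_s$. For example, the theorem applies at the Fermat point to hypersurfaces of every degree and dimension.

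To state the mixed results, recall the moduli space $\mathsf T$ of [CMV]. It parametrizes a principally polarized abelian variety $A$ of dimension $g$, a point $P\neq0$, and a basis $\alpha_0,\dots,\alpha_{2g}$ of $H^1_{\rm dR}(A,\{0,P\})$. Here $\alpha_0$ is the canonical class of weight zero, $\alpha_1,\dots,\alpha_g$ span $F^1$, and $\alpha_1,\dots,\alpha_{2g}$ map to a symplectic basis of $H^1_{\rm dR}(A)$. The *modular vector fields* $\mathsf v_{ij}$ and $\mathsf v_k$ are defined by
$$\nabla_{\mathsf v_{ij}}\alpha_i=-\alpha_{g+j},\qquad \nabla_{\mathsf v_{ij}}\alpha_j=-\alpha_{g+i},\qquad \nabla_{\mathsf v_k}\alpha_k=-\alpha_0,$$
with all other derivatives of the basis equal to zero.

**Theorem B.**

1. *Let $X\to S$ be the complement of a relative simple normal crossings divisor in a smooth projective family with geometrically connected fibres. Let $Y\subset X$ be finite étale over $S$. Then weakly integral horizontal sections of $H^1_{\rm dR}((X,Y)/S)$ are algebraic.*
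2. *Let $A\to S$ be an abelian scheme. If the formal isomonodromic deformation of a flat line bundle on $A_s$ is weakly integral, it is algebraic.*
3. *No nonconstant formal arc $\operatorname{Spf}K[[t]]\to\mathsf T$ tangent to the span of the modular vector fields is weakly integral.*

So the integrality seen at the cusp never occurs at an algebraic point of $\mathsf T$, in any genus or for any choice of parameter.

Both theorems rest on a result about the Cartier operator $\mathcal C_\mathfrak p$, which is recalled in §2.

**Theorem C.**

1. *Let $G\ne0$ be a semi-abelian variety over $K$, and let $\xi\in\operatorname{Lie}G$ and $\lambda\in H^1_{\rm dR}(G)$. Suppose that*
$$\mu\{\mathfrak p:(\mathcal C_\mathfrak p\lambda)(\xi)\neq0\}<\frac1{2\dim G}.$$
*Then there is a semi-abelian subvariety $B$ with $\xi\in\operatorname{Lie}B$ and $\lambda|_B=0$.*
2. *For every abelian variety $A/K$ and every subspace $\Lambda\subset H^1_{\rm dR}(A)$,*
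$$\mu(\dim\mathcal C_\mathfrak p\Lambda)\ge\tfrac12\dim\Lambda.$$
3. *Let $W$ be a subspace of the Lie algebra of an algebraic group over $K$, and let $\xi\in W$. If $\xi^{[p]}\in W \bmod\mathfrak p$ for almost all $\mathfrak p$, then $\xi\in\operatorname{Lie}H\subset W$ for some algebraic subgroup $H$.*

Bost's theorem [Bo, Theorem 2.3] and its density refinements (see [Ta]) assume that *all* of $W$ is stable under $p$-th powers. Part 3 needs only one vector, as does Wüstholz's analytic subgroup theorem [Wü].

Part 2 is sharp for CM elliptic curves. Applied to $\Lambda=H^0(A,\Omega^1)$, it shows that every abelian variety of dimension $g$ over $\mathbb Q$ has $a$-number at most $g/2$ on a set of primes with $\mu\ge1/(g+1)$.

We do not settle the conjecture at fibres that are not of abelian type, or for isomonodromy in higher rank.

### Method and credit

Section 2 uses an interpolation determinant in the style of Laurent. The gain from $p$-th powers of derivations comes from the Chudnovskys, André and Bost [CC, An2, Bo]. The gain from additive variables goes back to G. Chudnovsky. The additional point here is to weight directions unequally and to count the rank of the obstruction at each prime.

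Section 3 converts integrality into a condition on Frobenius, in the spirit of Dwork and of [LL]. Section 4 extends Theorem C(2) to tensors by the convexity argument of Kempf and Ramanan–Ramanathan, as used by Totaro [To]. Section 5 compares the two, and ends with Katz's finiteness argument [Ka].

## 2. The subgroup theorem modulo primes

Let $G$ be a semi-abelian variety, and write $H^1(G)=H^1_{\rm dR}(G/K)$. We use three standard facts (see [HW]).

- For a semi-abelian subvariety $B$, the sequence $0\to H^1(G/B)\to H^1(G)\to H^1(B)\to0$ is exact.
- Pullback to an extension of $G$ by a vector group is an isomorphism on $H^1$.
- On the universal vector extension $G^\natural$, each class is represented by a unique invariant form.

Apply the Cartier operator to local closed forms representing the reduction of $\lambda\in H^1(G)$. This gives a form $\mathcal C_\mathfrak p\lambda$ on $G\bmod\mathfrak p$, which is invariant, as one sees on $G^\natural$. The operation is functorial and $p^{-1}$-linear. For an invariant form $\eta$ and an invariant vector field $w$ on a commutative group, Cartier's formula reads
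$$(\mathcal C_\mathfrak p\eta)(w)^p=\eta(w^{[p]}).\tag{1}$$

**Proposition 2.1.** *Let $n=\dim G$. Let $\Xi\subset\operatorname{Lie}G$ and $\Lambda\subset H^1(G)$ be subspaces of dimensions $d,l\ge1$. Assume that*
$$\dim\bigl(\Lambda\cap H^1(G/B)\bigr)\le\frac ln\dim(G/B)\tag{2}$$
*for every semi-abelian subvariety $B\subset G_{\bar K}$. Let $r_\mathfrak p$ be the rank of the pairing $(\mathcal C_\mathfrak p\lambda)(\xi)$ between the reductions of $\Xi$ and $\Lambda$. Then $\mu(r_\mathfrak p)\ge dl/(2n)$.*

*Proof.* **Step 1: an auxiliary group.** Let $\operatorname{ev}:\operatorname{Lie}G^\natural\to\Lambda^\vee$ be evaluation of invariant forms. Put
$$\Gamma=(G^\natural\times\Lambda^\vee)\big/\{(u,-\operatorname{ev}u):u\in\ker(G^\natural\to G)\}.$$
This is an extension of $G$ by the vector group $\Lambda^\vee$.

The formula $\pi(x,y)=\operatorname{ev}x+y$ defines a projection $\pi:\operatorname{Lie}\Gamma\to\Lambda^\vee$. Its kernel $W$ maps isomorphically onto $\operatorname{Lie}G$. The invariant forms vanishing on $W$ are the forms $\lambda\circ\pi$ with $\lambda\in\Lambda$, and $\lambda\circ\pi$ represents the pullback of $\lambda$.

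Choose a basis $\partial_1,\dots,\partial_n$ of $W$ whose first $d$ members lift a basis of $\Xi$. Embed $\Gamma$ in projective space as in [Se], with coordinates $X_i$ and $X_0(0)\ne0$. Let $\Gamma_0$ be the preimage of an affine neighbourhood of $0\in G$. Let $f=(f_i)$ be a finite set of generators of $K[\Gamma_0]$.

The Lie algebra of $\Lambda^\vee$ acts locally nilpotently on $K[\Gamma_0]$. By the Leibniz rule, there is a constant $c_0$ with the following property:

$(*)$ A product of more than $c_0D$ elements of $\operatorname{Lie}\Lambda^\vee$ kills every monomial in $f$ of degree at most $D$.

**Step 2: interpolation.** Put $\kappa=1+l/n$. We claim that for each large integer $T$ there is an integer $D\asymp T^{1/\kappa}$ such that the matrix
$$\bigl(\partial^\alpha P(0)\bigr),\qquad |\alpha|\le T,\quad P\text{ a monomial in }f\text{ of degree}\le D,\tag{3}$$
has linearly independent rows. Rows are indexed by $\alpha\in\mathbb N^n$.

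We use the following case of Philippon's zero estimate [Ph, Théorème 2.1]. Suppose that a form of degree $D_0$, not identically zero on $\Gamma$, vanishes at $0$ to order greater than $(n+l)M$ along $W$. Then some connected algebraic subgroup $\Gamma'\ne\Gamma_{\mathbb C}$ satisfies
$$M^{\dim W'}\ll D_0^{\dim\Gamma/\Gamma'},$$
where $W'$ is the image of $W$ in $\operatorname{Lie}(\Gamma/\Gamma')$. The implied constant depends only on the embedded group.

Let $B$ be the image of $\Gamma'$ in $G$; it is defined over $\bar K$. If $\lambda\circ\pi$ vanishes on $\operatorname{Lie}\Gamma'$, then $\lambda|_B=0$. Hence (2) gives
$$\dim\Gamma/\Gamma'-\dim W'\le\dim\bigl(\Lambda\cap H^1(G/B)\bigr)\le\frac ln\dim G/B\le\frac ln\dim W'.$$
Thus $0<\dim\Gamma/\Gamma'\le\kappa\dim W'$. It follows that the order of vanishing is at most $c_1D_0^\kappa$.

Let $(\varphi_j)$ be a basis of the space of functions $Q/X_0^{D_0}$ on $\Gamma$, with $Q$ a form of degree $D_0$. It has at least $c_2D_0^{\kappa n}$ elements. Order $\mathbb N^n$ by degree and then lexicographically. Call $\alpha$ *new* if the row $(\partial^\alpha\varphi_j)_j$ is not a $K(\Gamma)$-linear combination of earlier rows.

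By the zero estimate, the rows with $|\alpha|\le c_1D_0^\kappa$ already have full column rank. So there are at least $c_2D_0^{\kappa n}$ new indices, and all lie in this range. Differentiating a linear relation shows that the set of new indices is stable under decreasing a coordinate. If $(T,\dots,T)$ is not new, then every new index has a coordinate less than $T$, whence
$$c_2D_0^{\kappa n}\le nT(c_1D_0^\kappa+1)^{n-1}.$$
This fails for a suitable $D_0\asymp T^{1/\kappa}$. For that $D_0$, the $\varphi_j$ span all jets of order $\le T$ along $W$ at a general point $x\in\Gamma(\bar K)$.

To return to the origin, write
$$(X_i/X_0)(x+y)=L_i(f(x),f(y))/L_0(f(x),f(y)),$$
with fixed polynomials $L_i$ and $L_0(f(0),f(0))\neq0$. For general $x$, the functions $y\mapsto L_0^{D_0}\varphi_j(x+y)$ are polynomials in $f(y)$ of degree $O(D_0)$. They span the jets at $0$, because $L_0$ is a unit there. This proves the claim.

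**Step 3: the determinant and its archimedean size.** Fix an integer $\rho\ge1$. From now on implied constants may depend on $\rho$, but not on $T$. Let
$$\mathcal A=\{\alpha\in\mathbb N^n:\alpha_1+\dots+\alpha_d+\rho(\alpha_{d+1}+\dots+\alpha_n)\le T\}.$$
Put $N=\#\mathcal A$ and $E=\sum_{\alpha\in\mathcal A}\alpha_1$. Then $E\sim NT/(n+1)$. For large $T$,
$$\sum_{\alpha\in\mathcal A}|\alpha|\le dE+\frac{NT}\rho\le\Bigl(d+\frac{n+2}\rho\Bigr)E.$$
Choose a nonzero $N\times N$ minor $\Delta$ of (3) with row set $\mathcal A$.

Fix a complex embedding of $K$. By [Se], on $W_{\mathbb C}$ we can write $f_i\circ\exp=\vartheta_i/\vartheta_0$, where the $\vartheta_i$ are entire, $\vartheta_0(0)=1$, and $\log|\vartheta_i(z)|\le c_3(1+|z|^2)$.

Multiplying all the column functions by $\vartheta_0^D$ is a unitriangular row operation, since $\mathcal A$ is stable under decreasing coordinates. Apply Cauchy's inequality with radius $R=(T/D)^{1/2}$. The resulting entries in row $\alpha$ are at most $(T/R)^{|\alpha|}\exp(O(T))$. Therefore
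$$\log|\Delta|\le\Bigl(d+\frac{n+2}\rho\Bigr)E\log(T/R)+O(NT).\tag{4}$$

**Step 4: divisibility.** Outside a fixed finite set of primes, $\Delta$ is integral. At the exceptional primes $\operatorname{ord}_\mathfrak p\Delta\ge-O(NT)$, because the $\partial_if_j$ are fixed polynomials in $f$.

Let $\mathfrak p$ be a good prime with $p>\rho$. By (1), the $O$-span of $\partial_1,\dots,\partial_d$ has a basis $w_1,\dots,w_d$ with $\pi(w_i^{[p]})\equiv0$ for $i\le d-r_\mathfrak p$. Put $w_i=\partial_i$ for $i>d$. Replacing the operators $\partial^\alpha$, $\alpha\in\mathcal A$, by the $w^\alpha$ changes $\Delta$ by a unit.

For $i\le d$, write
$$w_i^p-w_i'=u_i+p\psi_i,$$
where $w_i'\in W_O$, $u_i\in\operatorname{Lie}\Lambda^\vee_O$, and $w_i'+u_i$ lifts $w_i^{[p]}$. We take $u_i=0$ for $i\le d-r_\mathfrak p$. The operator $\psi_i$ preserves the coordinate ring of the model of $\Gamma_0$ over $O$. All these operators are invariant, so they commute.

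Put $k_i=\lfloor\alpha_i/p\rfloor$, and replace $w^\alpha$ by
$$\prod_{i\le d}w_i^{\alpha_i-pk_i}(w_i^p-w_i')^{k_i}\prod_{i>d}w_i^{\alpha_i}.$$
Give $w_i$ weight $1$ for $i\le d$ and weight $\rho$ otherwise. Since $p>\rho$, the new operator differs from $w^\alpha$ by monomials of smaller weight. Their exponents lie in $\mathcal A$, so the determinant is unchanged.

The new row has valuation at least $\sum_{i\le d-r_\mathfrak p}k_i$. By $(*)$, it also has valuation at least $\sum_{i\le d}k_i-c_0D$. Summing over $\mathcal A$ gives
$$\operatorname{ord}_\mathfrak p\Delta\ge(d-r_\mathfrak p)\frac Ep-dN,\qquad \operatorname{ord}_\mathfrak p\Delta\ge d\frac Ep-(d+c_0D)N.\tag{5}$$

**Step 5: the product formula.** Put
$$\Pi(x,y)=\frac1{[K:\mathbb Q]}\sum_{\mathfrak p:\ x<p\le y}r_\mathfrak p\frac{\log\mathrm N\mathfrak p}p.$$
Use the first bound in (5) for $T/D<p\le T$, and the second for $\rho<p\le T/D$. The estimates of Chebyshev and Mertens give
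$$\frac1{[K:\mathbb Q]}\sum_\mathfrak p\operatorname{ord}_\mathfrak p(\Delta)\log\mathrm N\mathfrak p\ge E\bigl(d\log T-\Pi(T/D,T)\bigr)-O(NT).$$
Compare this with (4) by the product formula, and divide by $E$:
$$\Pi(T/D,T)\ge\frac d2\log(T/D)-\frac{n+2}\rho\log T-O(1).$$

We have $T/D\asymp T^\beta$, where $\beta=l/(n+l)$. Changing an endpoint by a bounded factor changes $\Pi$ by $O(1)$. Since $\rho$ is arbitrary, for every $\varepsilon>0$ and all large $x$ we obtain
$$\Pi(x^\beta,x)\ge\Bigl(\frac{dl}{2n}-\varepsilon\Bigr)(\log x-\log x^\beta).$$
Summing over $x,x^\beta,x^{\beta^2},\dots$, down to a fixed threshold, proves the proposition. ∎

**Proof of Theorem C.** (1) Let $B$ be the smallest semi-abelian subvariety with $\xi\in\operatorname{Lie}B$. Suppose that $\lambda|_B\ne0$. After enlarging $K$, choose a semi-abelian subvariety $B'\subset B$ that is maximal over $\bar K$ with $\lambda|_{B'}=0$.

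Then $\lambda|_B$ descends to $B/B'$. By maximality of $B'$, the line it spans satisfies (2). By minimality of $B$, the image of $\xi$ is nonzero. Proposition 2.1 for $B/B'$ now contradicts the hypothesis.

(2) For an abelian subvariety $B\subset A$, functoriality gives, for almost all $\mathfrak p$,
$$\dim\mathcal C_\mathfrak p\Lambda\ge\dim\mathcal C_\mathfrak p\bigl(\Lambda\cap H^1(A/B)\bigr)+\dim\mathcal C_\mathfrak p(\Lambda|_B).$$
By induction we may assume that $A$ is geometrically simple. Then (2) is automatic, and Proposition 2.1 applies with $\Xi=\operatorname{Lie}A$.

(3) Let $H$ be the smallest algebraic subgroup with $\xi\in\operatorname{Lie}H$. It is connected and commutative, hence an extension of a semi-abelian variety by a vector group.

A linear form vanishing on $W$ defines an invariant form $\eta$ on $H$. By formula (1), part (1) and the minimality of $H$, the class of $\eta$ is zero. So $\eta=dh$ for a regular function $h$ with $h(0)=0$. Invariance of $\eta$ makes $h$ a homomorphism to $\mathbb G_a$. Since $\eta(\xi)=0$, minimality gives $h=0$. Thus $\operatorname{Lie}H\subset W$. ∎

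## 3. Integrality and Frobenius

Let $X\to S$ be the complement of a relative simple normal crossings divisor, possibly empty, in a smooth projective family. Put $\mathcal V=H^m_{\rm dR}(X/S)$ and $V=\mathcal V_s$. Let $\sigma=\sigma_\mathfrak p$ be the Frobenius of $O$.

We use the strong divisibility of crystalline cohomology ([BO, §8], [Fa, Theorem 6.2]) in the following form, valid for almost all $\mathfrak p$.

**(F1)** Crystalline Frobenius is a $\sigma$-linear bijection $\Phi$ of $V\otimes K_\mathfrak p$, with $p^mV_O\subset\Phi V_O\subset V_O$. For every $O[[t]]$-point $\gamma$ of $S$ centred at $s$, it extends to a horizontal endomorphism of $\gamma^*\mathcal V$, semilinear for $t\mapsto t^p$. In a basis adapted to the Hodge filtration, with levels $h_j$, its matrix is
$$\Phi(t)=\Theta(t)\operatorname{diag}(p^{h_j}),\qquad\Theta(t)\in\mathrm{GL}_r(O[[t]]).$$
For $m=1$, the map $p\Phi^{-1}$ reduces to the Cartier operator.

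For a formal arc $\gamma:\operatorname{Spf}K[[t]]\to S$ centred at $s$, take horizontal sections along $\gamma$ and put
$$U^i=U^i(\gamma)=\{w\in V:\hat w\in F^i\gamma^*\mathcal V\}.$$
This is a decreasing filtration by $K$-subspaces, with $U^0=V$ and $U^i\subset F^iV$.

**Lemma 3.1.** *There is an integer $e$, depending only on the family and $\gamma$, such that the following holds for almost all $\mathfrak p$. If $v\in V_O$, and both $\gamma$ and $\hat v$ are $\mathfrak p$-integral to order $ep$, then*
$$\Phi^{-1}v\in\sum_{i=0}^mp^{-i}U^i_O.$$

*Proof.* Fix an algebraic frame near $s$ adapted to the Hodge filtration. Choose $e$ so large that, for $1\le i\le m+1$, the $K$-linear map
$$J_i:V\to(\gamma^*\mathcal V/F^i)/(t^e),\qquad w\mapsto\hat w,$$
has kernel $U^i$. For almost all $\mathfrak p$, it embeds $V_O/U_O^i$ as a direct summand of the standard lattice in the target.

Truncating local coordinates of $\gamma$ gives an $O[[t]]$-point congruent to $\gamma$ modulo $t^{ep}$. This does not change horizontal sections modulo $t^{ep}$. Put $w=\Phi^{-1}v$. Horizontality of Frobenius gives
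$$\hat v(t)\equiv\Theta(t)\operatorname{diag}(p^{h_j})\,\hat w^\sigma(t^p)\pmod{t^{ep}}.$$

Hence each $p^{h_j}\hat w_j$ is integral to order $e$, and so $p^{i-1}J_i(w)$ is integral. Thus the image of $w$ modulo $U^i$ lies in $p^{1-i}(V_O/U^i_O)$ for every $i$. In a basis adapted to $U^\bullet$, this is the assertion. ∎

## 4. A lower bound for motives of abelian type

We need one consequence of André's theory [An1, Théorèmes 0.4 and 0.6.2].

**(F2)** Motives of abelian type over $\bar{\mathbb Q}$ form a semisimple tensor category, and every morphism between their Hodge realizations is motivated. The de Rham realization of such a morphism is defined over a number field and commutes with $\Phi$ at almost all primes.

The last assertion holds because motivated classes are built from algebraic cycles and inverses of Lefschetz isomorphisms. For Hodge classes on abelian varieties it is due to Deligne, Ogus and Blasius; see [Ta, §2].

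For a subspace $\Lambda\subset V=H^m_{\rm dR}(X_s)$, put
$$\delta_\mathfrak p(\Lambda)=\operatorname{length}_O\bigl(\Lambda_O/(\Lambda_O\cap\Phi V_O)\bigr).$$
By (F1), $0\le\delta_\mathfrak p(\Lambda)\le m\dim\Lambda$.

**Proposition 4.1.** *If $X_s$ is smooth, projective and of abelian type, then every $K$-subspace $\Lambda\subset V$ satisfies*
$$\mu(\delta_\mathfrak p(\Lambda))\ge\frac m2\dim\Lambda.$$

We first prove a lemma of linear algebra. Let $H$ be a finite-dimensional vector space and $0\ne x\in H^{\otimes a}$. For a basis $(e_i)$ of $H$, let $\operatorname{supp}x\subset\mathbb N^{\dim H}$ be the set of multidegrees of the basis tensors occurring in $x$. If $N\subset H$ is spanned by part of the basis, put
$$\ell_N(x)=\max_{\nu\in\operatorname{supp}x}\ \sum_{e_i\notin N}\nu_i.$$
This number depends only on $N$ and $x$.

**Lemma 4.2.** *Over $\bar K$, there are finitely many subspaces $\Lambda_j\subset H$ and real numbers $b_j\ge0$, with $\sum b_j\dim\Lambda_j=a$, such that*
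$$\ell_N(x)\ge\sum_jb_j\dim\bigl(\Lambda_j/(\Lambda_j\cap N)\bigr)\quad\text{for all subspaces }N\subset H.$$
*For almost all $\mathfrak p$, the same inequality holds for all subspaces of $H\bmod\mathfrak p$.*

*Proof.* Over all bases and all $q\in\mathbb R^{\dim H}$, maximize
$$\min_{\nu\in\operatorname{supp}x}\langle\nu,q\rangle-\tfrac12|q|^2.$$
For a fixed basis, the unique maximizer is the point of the convex hull of $\operatorname{supp}x$ nearest to $0$. There are finitely many possible supports, so a global maximum exists. The value of the expression depends only on the real filtration $H^y=\operatorname{span}\{e_i:q_i\ge y\}$. Fix a maximizing filtration.

Given $N$, choose a basis adapted to both $N$ and this filtration. In that basis $q$ is again a maximizer, so it lies in the convex hull of the support. Hence $q_i\ge0$, $\sum q_i=a$, and
$$\ell_N(x)\ge\sum_{e_i\notin N}q_i=\int_0^\infty\dim\bigl(H^y/(H^y\cap N)\bigr)\,dy.$$
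The integral is a finite sum, and $\int_0^\infty\dim H^y\,dy=a$. This proves the first assertion.

Now spread out the data. The subspaces violating the inequality form a constructible subset of a finite union of Grassmannians. Its generic fibre is empty, so by Chevalley's theorem almost all its fibres are empty. ∎

**Proof of Proposition 4.1.** For a nonzero tensor $x$, put $\delta_\mathfrak p(x)=\operatorname{ord}x-\operatorname{ord}\Phi^{-1}x$, with valuations taken relative to the integral lattice. Let $k=\dim\Lambda\geq1$, and let $x$ span $\bigwedge^k\Lambda\subset V^{\otimes k}$. Taking determinants gives $\delta_\mathfrak p(\Lambda)=\delta_\mathfrak p(x)$.

A Tate twist $V^{\otimes k}(-b)$ is a motivic direct summand of $H^{\otimes a}$, where $H=H^1(A)$ for some abelian variety $A$ and $a=mk+2b$. Indeed, a polarization makes $\mathbb Q(-1)$ a summand of $H^{\otimes2}$, and direct sums are absorbed by replacing $A$ with a power.

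For almost all $\mathfrak p$, the inclusion and projection are integral and commute with Frobenius. So the image $x'\in H^{\otimes a}$ of $x$ satisfies $\delta_\mathfrak p(x')=\delta_\mathfrak p(\Lambda)+b$.

The lattice $\Phi H_O$ is the preimage in $H_O$ of $N_\mathfrak p=\ker\mathcal C_\mathfrak p$. Using a basis of $H_O$ adapted to it, we see that $\delta_\mathfrak p(x')\ge\ell_{N_\mathfrak p}(x'\bmod\mathfrak p)$. Lemma 4.2 now gives
$$\delta_\mathfrak p(\Lambda)+b\ge\sum_jb_j\dim\mathcal C_\mathfrak p\Lambda_j.$$
By Theorem C(2), the right side has lower mean at least $a/2=mk/2+b$. ∎

## 5. Proof of Theorem A

Gauss–Manin connections have regular singularities. Hence $\hat v$ is algebraic exactly when $v$ has finite monodromy orbit.

We may assume that $S$ is a curve. If $\dim S\geq2$, replace $S$ by an affine neighbourhood of $s$, blow up $s$, and take a general linear curve section. This curve meets the exceptional divisor. By the Lefschetz theorem for quasi-projective varieties, its fundamental group surjects onto that of $S$. Pullback can only shrink $\Sigma_e$, up to finitely many primes.

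Let $\gamma$ be the arc given by a local parameter at $s$, and take $U^i$ and $e$ from §3. By analytic continuation, $U^i_{\mathbb C}$ is stable under monodromy.

### 5.1. Part 1

Put $V_B=H^m(X_s(\mathbb C),\mathbb Q)$ and $\mathcal D_B=\operatorname{End}_{\pi_1}(V_B)$. By Deligne's semisimplicity and fixed part theorems [De, §§4.1–4.2], the representation $V_B$ is semisimple and $\mathcal D_B$ is a Hodge substructure of $\operatorname{End}V_B$. Its centre $Z$ consists of Hodge classes, because a connected group acting by automorphisms of an étale algebra acts trivially.

By regularity, $\mathcal D_B\otimes\mathbb C=\mathcal D\otimes_K\mathbb C$, where $\mathcal D=\operatorname{End}_\nabla\mathcal V\subset\operatorname{End}V$.

Apply (F2) to the elements of $Z$ and to a Hodge projector onto $\mathcal D_B$. After enlarging $K$, for almost all $\mathfrak p$ the map $\Phi$ commutes with $Z$ and normalizes $\mathcal D\otimes K_\mathfrak p$. Take $K$ Galois over $\mathbb Q$ and large enough to split $Z$ and $\mathcal D$. Then
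$$V=\bigoplus_{\iota:Z\to K}V_\iota\otimes M_\iota,\qquad \mathcal D=\prod_\iota\operatorname{End}M_\iota,\qquad U^i=\bigoplus_\iota V_\iota\otimes M^i_\iota.$$
Here the $V_\iota\otimes\mathbb C$ are pairwise nonisomorphic irreducible monodromy representations. Put
$$u_\iota=\frac{\sum_{i\ge1}\dim M_\iota^i}{\dim M_\iota}.$$

Suppose that $\hat v$ is not algebraic. Then some component $v_\iota$ has infinite orbit. Let $Z_0$ be the field factor of $Z$ through which $\iota$ factors, and let $V_0$ be the corresponding summand of $V$. It is the fibre of a polarized rational variation of Hodge structure with infinite monodromy.

The Hodge filtration of this variation is not horizontal. Otherwise monodromy would preserve both a lattice and the positive definite Hodge form, and would be finite. So $U^i\cap V_0\ne F^iV_0$ for some $i$.

Hodge symmetry gives $\sum_{i\ge1}\dim F^iV_0=\frac m2\dim V_0$. The eigenspaces of $Z_0$ on $V_0$ all have the same dimension. Hence the average $\bar u$ of the $u_{\iota'}$ over the embeddings $\iota':Z_0\to K$ satisfies
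$$\bar u=\frac{\sum_{i\ge1}\dim(U^i\cap V_0)}{\dim V_0}\le\frac m2-\frac1r.\tag{6}$$

Put $\Lambda=\mathcal Dv_\iota$. It is spanned by the images of $v$ under finitely many horizontal algebraic endomorphisms. For almost all $\mathfrak p\notin\Sigma_e(\hat v)$, Lemma 3.1 therefore applies to every element of $\Lambda_O$.

The space $\Phi^{-1}(\Lambda\otimes K_\mathfrak p)$ is a $\mathcal D$-submodule. By semilinearity, $Z$ acts on it through $\iota'=\sigma_\mathfrak p^{-1}\circ\iota$. It thus has the form $L\otimes M_{\iota'}$ for a subspace $L\subset V_{\iota'}\otimes K_\mathfrak p$. With $L_O=L\cap V_{\iota',O}$, Lemma 3.1 gives
$$L_O\otimes M_{\iota',O}\ \subset\ \Phi^{-1}\Lambda_O\ \subset\ L_O\otimes\sum_ip^{-i}M^i_{\iota',O}.$$
The first inclusion has colength $\delta_\mathfrak p(\Lambda)$, and the composite has colength $u_{\iota'}\dim\Lambda$. Using the trivial bound at the primes of $\Sigma_e(\hat v)$, we get, for almost all $\mathfrak p$,
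$$\frac{\delta_\mathfrak p(\Lambda)}{\dim\Lambda}\le u_{\sigma_\mathfrak p^{-1}\circ\iota}+m\,\mathbf 1_{\Sigma_e(\hat v)}(\mathfrak p).$$

The primes above a given $p$ have equal weights in the definition of $\mu$, and their Frobenius elements cover a conjugacy class uniformly. By Chebotarev's theorem, $\sigma_\mathfrak p$ is therefore equidistributed in $\operatorname{Gal}(K/\mathbb Q)$ for these weights. So the means of the first term on the right converge to $\bar u$.

Proposition 4.1 yields
$$\frac m2\le\bar u+m\,\mu(\Sigma_e(\hat v)).$$
Together with (6), this proves part 1.

### 5.2. Part 2

The connection $\mathcal V$ is self-dual, and its tensor constructions are semisimple. Every subquotient therefore embeds in a sum of tensor powers $\mathcal V^{\otimes a}$. For $a\geq1$, this power is a summand of the cohomology of the $a$-fold fibre power of $X$, whose fibre at $s$ is of abelian type. Part 1 applies to each component.

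### 5.3. Part 3

By Chevalley's theorem, there are a representation $\varrho$ of $\mathrm{GL}_r$ and a vector $v$ such that the orbit of $y$ is equivariantly isomorphic to the orbit of the line $[v]$. Normalize one coordinate of $v$ to be $1$, and write
$$\varrho(\Psi)v=h(t)z(t),$$
where $h$ is that coordinate of $\varrho(\Psi)v$. Then $h(0)=1$, and $z$ is weakly integral.

The matrices $\Psi^{\pm1}$ are integral to order $p$, by the recursion for their coefficients. From
$$\Psi(t)=\Phi(t)\Psi^\sigma(t^p)\Phi(0)^{-1}$$
we see that $p^m\Psi^{\pm1}$ are integral to order $p^2$. So $p^b\varrho(\Psi)^{\pm1}$ are integral to order $p^2$, for some $b\ge1$ independent of $\mathfrak p$.

Fix any $e$, take $\mathfrak p\notin\Sigma_{2be}(z)$ with $p$ large, and put $M=2bep<p^2$. Then $p^bh$ is integral to order $M$. So is $p^bh^{-1}$, because $h^{-1}v=\varrho(\Psi)^{-1}z$. The truncations $h_1,h_2$ of $h,h^{-1}$ modulo $t^M$ therefore satisfy
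$$h_1h_2-1\in p^{-2b}t^MO[t].$$

Suppose that the coefficient of $t^j$ in $h_1$ is not integral. Its Newton polygon then gives a root of valuation at least $1/j$. Evaluating at this root gives $0\ge M/j-2b$, so $j\ge ep$.

Thus $h$, and hence $\varrho(\Psi)v$, is integral to order $ep$. So $\varrho(\Psi)v$ is weakly integral. By part 2, $v$ has finite monodromy orbit, and $\Psi y$ is algebraic. ∎

### 5.4. Complex initial conditions

**Corollary 5.1.** *Let $X\to S$ be a smooth projective family over a smooth connected complex variety, and let $s\in S(\mathbb C)$ be a point with $X_s$ of abelian type. Let $\hat v$ be a formal horizontal section of $H^m_{\rm dR}(X/S)$ at $s$. Suppose that its coefficients of degree $<\omega(p)$ lie in $R\otimes\mathbb Z_{(p)}$, where $R\subset\mathbb C$ is a finitely generated ring and $\omega(p)/p\to\infty$. Then $\hat v$ is algebraic.*

*Proof.* Enlarge $R$ and spread out all the data smoothly over it, including the varieties and cycles that exhibit $X_s$ as being of abelian type. We may assume that the resulting family of bases is topologically locally trivial over $(\operatorname{Spec}R)(\mathbb C)$.

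The initial vectors with finite monodromy orbit then form a holomorphic subbundle over this space. If $v$ lies outside it, so does its specialization at a nearby $\bar{\mathbb Q}$-point. That specialization is weakly integral and has a fibre of abelian type, contradicting Theorem A. ∎

## 6. Proof of Theorem B

Let $X\to S$ be as in Theorem B(1), and let $G$ be the semi-abelian Albanese variety of $X_s$. Then $V=H^1_{\rm dR}(X_s)=H^1(G)$ and $F^1V=(\operatorname{Lie}G)^\vee$.

For an arc $\gamma$ centred at $s$, let $B_\gamma\subset G$ be the smallest semi-abelian subvariety whose Lie algebra contains the annihilator $U^1(\gamma)^\perp$.

**Lemma 6.1.** *If the arc $(\gamma,\hat v)$ in the total space of $H^1_{\rm dR}(X/S)$ is weakly integral, then $v|_{B_\gamma}=0$.*

*Proof.* By Lemma 3.1 and (F1), we have $\mathcal C_\mathfrak pv\in U^1\bmod\mathfrak p$ outside a set of primes with $\mu=0$. Apply Theorem C(1) to each vector in a basis of $(U^1)^\perp$, and take the sum of the resulting subvarieties. ∎

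**Lemma 6.2.** *If $S$ is a curve and $\gamma$ is given by a local parameter, then every class in $H^1(G/B_\gamma)$ has finite monodromy orbit.*

*Proof.* Let $H'$ be the sum of all rational mixed Hodge substructures of $H^1(X_s)$ whose $F^1$ lies in $U^1_{\mathbb C}$. It contains the Betti cohomology of $G/B_\gamma$. By strictness, $F^1H'\subset U^1_{\mathbb C}$.

A monodromy transformation preserves the weight filtration and $U^1_{\mathbb C}$. Its restriction to $H'$ is therefore a morphism of mixed Hodge structures. By strictness again, its image lies in $H'$.

On $\operatorname{gr}_1H'$, monodromy thus preserves a lattice and a polarized Hodge structure, so it acts through a finite group. On $\operatorname{gr}_2H'$ it acts through permutations of the boundary components. An automorphism of a mixed Hodge structure is determined by its action on the weight-graded pieces. Hence the action on $H'$ is finite. ∎

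We also use an elementary observation. If a form $\eta$ over $O[[t]]$ is congruent modulo $t^{ep-1}dt$ to $dh$, with $h\in O[[t]]$, then
$$\mathcal C_\mathfrak p\eta\equiv0\pmod{t^{e-1}dt}.\tag{7}$$

**Proof of B(1).** The connection has regular singularities, so we may restrict to a curve as in §5. The kernel of
$$H^1_{\rm dR}((X,Y)/S)\to H^1_{\rm dR}(X/S)$$
has finite monodromy. By Lemmas 6.1 and 6.2, the image of a weakly integral horizontal section $\hat v$ is algebraic.

After a finite étale cover and shrinking $S$, we can therefore write
$$\hat v=v_1+\sum_jh_jw_j.$$
Here $v_1$ is an algebraic section, the $w_j$ form a horizontal algebraic basis of the kernel, and the $h_j$ are weakly integral series. Horizontality shows that each $dh_j$ is an algebraic one-form $\eta_j$ on $S$.

For large $p$, the form $\mathcal C_\mathfrak p\eta_j$ has at most simple poles on the boundary of $S$. If it is nonzero, its order at $s$ is thus bounded independently of $\mathfrak p$. By (7) with $e$ large, it is zero outside a set of primes with $\mu=0$.

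Theorem C(1), applied to the Albanese variety of $S$ and a basis of its Lie algebra, shows that $\eta_j$ is exact. So every $h_j$ is algebraic. ∎

**Proof of B(2).** Let $\mathcal M\to S$ be the moduli space of rigidified flat line bundles on the fibres of $A$. It is the universal vector extension of $A^\vee$. The isomonodromic deformation is a formal section of $\mathcal M$. Let $\chi$ be its monodromy character. Restrict to a curve as in §5, obtaining an arc $\gamma$ in $\mathcal M$.

Over $\mathcal M$, the complement of the zero section in the universal line bundle is a semi-abelian scheme $\mathcal G$. It is the complement of two disjoint divisors in a $\mathbb P^1$-bundle, so Lemma 6.1 applies to it.

The connection form $\eta$ is an algebraic section of $F^1H^1_{\rm dR}(\mathcal G/\mathcal M)$. Its periods are generated by $2\pi i$ and logarithms of values of $\chi$, so it is horizontal along $\gamma$. Consequently
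$$U^1(\gamma)=U^1_A\oplus K\eta,$$
where $U^1_A$ is the corresponding subspace for $A$.

By Lemma 6.1, $\eta$ vanishes on $B_\gamma$. Thus $B_\gamma$ is a finite horizontal multisection over its image $B\subset A_s$. A power $\chi^k$ is therefore trivial on $\pi_1(B)$, and comes from $A_s/B$.

Moreover $\operatorname{Lie}B\supset(U_A^1)^\perp$. By Lemma 6.2, $H^1(A_s/B)$ is fixed pointwise after a finite étale cover of the original base $S$. By the theorem of the fixed part [De, §§4.1, 4.4], the quotient map extends over this cover to a homomorphism from $A$ to the constant abelian scheme $A_s/B$.

The deformation of $\chi^k$ is then the pullback of a constant flat bundle, so it is algebraic. Since multiplication by $k$ on $\mathcal M$ is finite, the deformation of $\chi$ is algebraic too. ∎

**Proof of B(3).** Let $\gamma$ be a weakly integral arc tangent to the span of the modular vector fields. Let $A$ be the abelian variety at its centre. Write $\bar\alpha_i$ for the image of $\alpha_i$ in absolute cohomology.

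The classes $\bar\alpha_{g+1},\dots,\bar\alpha_{2g}$ span $H^1(A)$ modulo $F^1$. For an abelian subvariety $B$, the map $H^1(A,\mathcal O)\to H^1(B,\mathcal O)$ is onto. Hence:

$(**)$ These classes cannot all vanish on a nonzero abelian subvariety.

They are horizontal along $\gamma$, so Lemma 6.1 and $(**)$ give $B_\gamma=0$. Thus $U^1(\gamma)=F^1$, and the coefficients of the $\mathsf v_{ij}$ in $d\gamma/dt$ vanish. The Kodaira–Spencer map is then zero along $\gamma$, and all the $\bar\alpha_i$ are horizontal. So the framed abelian variety is constant, and the marked point defines an arc $P(t)$ in $A$.

Represent $\bar\alpha_{g+i}$ by a closed form $\eta_i$ on an affine open set containing $0$ and $P(0)$. Near $\gamma(0)$, on the fibre of $\mathsf T$ over this framed abelian variety, we have
$$\alpha_{g+i}=\eta_i+c_i\alpha_0$$
with regular functions $c_i$. The integral of $\alpha_0$ from $0$ to $P$ is $-1$. Horizontality of $\alpha_{g+i}$ therefore says that $P^*\eta_i=d(c_i\circ\gamma)$.

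Suppose that $P(t)$ is nonconstant, with leading term $\xi t^k$, where $0\neq\xi\in\operatorname{Lie}A$. Take $e>k$. For almost all $\mathfrak p\notin\Sigma_e(\gamma)$, apply (7) to a truncation of $\gamma$. The coefficient of $t^{k-1}dt$ gives
$$(\mathcal C_\mathfrak p\bar\alpha_{g+i})(\xi)=0\qquad(1\le i\le g).$$
By Theorem C(1), all these classes vanish on the smallest abelian subvariety tangent to $\xi$. This contradicts $(**)$.

So $P$ is constant. The classes $\alpha_1,\dots,\alpha_g$ are the unique lifts to $F^1$ of constant classes, so they are constant too. The coefficients of the $\mathsf v_k$ in $d\gamma/dt$ therefore vanish, and $\gamma$ is constant. ∎
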